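# Fully Dynamic Minimum Spanning Forests in O(log³ n) Amortized Time

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic data structure that maintains the minimum spanning forest of an $n$-vertex graph under edge insertions and deletions in $O(\log^3 n)$ amortized time per update. The best previous bounds were $O(\log^4 n)$, by Holm, de Lichtenberg and Thorup (1998), and $O(\log^4 n/\log\log n)$ on the word RAM, by Holm, Rotenberg and Wulff-Nilsen (2015). Our structure accesses weights only by comparisons and uses only balanced search trees and standard dynamic trees.

Earlier structures keep logarithmically many independent deletions-only structures, and one deletion can force logarithmically many edges to be reinserted. We use nested graphs, defined by insertion time, and pass at most one edge from each graph to the next. When it arrives, this edge is the heaviest on a cycle, so it leaves the Kruskal reconstruction tree unchanged. We show that such insertions can be supported within the $O(\log^2 n)$ bound known for deletions alone.

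## 1. Introduction

In the *fully dynamic minimum spanning forest* (MSF) problem, a graph on $n$ fixed vertices starts without edges. Weighted edges are inserted and deleted online. After each update we must report the edges that enter and leave the MSF.

With insertions only, dynamic trees solve the problem in $O(\log n)$ time per update [15]. Bicsi and Budău [3] recently obtained this bound, amortized, with two arrays and one loop, and interpreted their structure through the Kruskal reconstruction tree. With deletions only, Holm, de Lichtenberg and Thorup [10] achieve $O(\log^2 n)$ amortized time per edge. The known bounds for the general problem are considerably larger.

| Reference | Update time | Type |
|---|---|---|
| Frederickson [6] | $O(\sqrt m)$, for $m$ edges | deterministic, worst case |
| Eppstein, Galil, Italiano, Nissenzweig [5] | $O(\sqrt n)$ | deterministic, worst case |
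| Henzinger, King [9] | $O(n^{1/3}\log n)$ | deterministic, amortized |
| Holm, de Lichtenberg, Thorup [10] | $O(\log^4 n)$ | deterministic, amortized |
| Holm, Rotenberg, Wulff-Nilsen [11] | $O(\log^4 n/\log\log n)$ | word RAM, amortized |
| **This paper** | $O(\log^3 n)$ | deterministic, amortized |

The bound of [11] uses randomized integer sorting; the deterministic version has an extra factor of $\log\log\log n$. A separate line of work concerns worst-case time. It reached $n^{o(1)}$ [13, 4], and recently Meierhans, Probst Gutenberg and Yeh [12] obtained a randomized polylogarithmic bound using expander decompositions. The best lower bound is $\Omega(\log n)$ [14].

### Results

**Theorem 1.** *There is a deterministic data structure that maintains the MSF of an initially empty simple graph on $n$ vertices and processes any $t$ insertions and deletions in $O(t\log^3 n)$ total time. It accesses weights only by comparisons. It uses $O(m+n\log^2 n)$ space, where $m$ is the current number of edges.*

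To our knowledge, this is the first improvement in the exponent of the logarithm since 1998, with or without randomization. The MSF is kept in a dynamic tree, so connectivity queries and the bottleneck-distance queries of [3] take $O(\log n)$ time.

The same structure is faster on short-lived edges. Number the updates $1,\dots,t$. The *lifetime* $\lambda(e)$ of an edge is its deletion time minus its insertion time, where the deletion time is $t+1$ if the edge is never deleted.

**Theorem 2.** *The total time of the structure of Theorem 1 is also*
$$O\Big(\Big(t+\sum_e \log\lambda(e)\Big)\log^2 n\Big).$$
*The lifetimes need not be known in advance.*

### The idea

The structures of [10, 11] use a reduction due to Henzinger and King. The non-tree edges are distributed over $O(\log n)$ deletions-only structures, which are merged like the digits of a binary counter. An inserted edge takes part in $O(\log n)$ rebuilds, amortized, and so costs $O(\log^3 n)$ in [10]. On a deletion, every structure proposes a replacement edge. The lightest proposal enters the MSF, and *the others must be inserted again*. These reinsertions cause the fourth logarithm.

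We eliminate them as follows. Consider nested graphs $G=G_0\supseteq G_1\supseteq\cdots$, where $G_j$ consists of the current edges inserted up to the last time divisible by $2^j$. Between two such times, $G_j$ only loses edges. Layer $j$ computes $\mathrm{MSF}(G_j)$ from $\mathrm{MSF}(G_{j+1})$ and the at most $2^j$ edges of $G_j\setminus G_{j+1}$.

A deletion brings at most one new edge into $\mathrm{MSF}(G_{j+1})$. So layer $j$ receives at most one edge, however many layers precede it.

The price is that a layer now has to handle insertions. However, if the new edge is inserted *before* the deletion is carried out, it is the heaviest edge on a cycle. It therefore changes none of the components formed by Kruskal's algorithm, which are the nodes of the reconstruction tree. Between rebuilds these components only shrink, and we charge the work to the decrease in the logarithms of their sizes. This gives $O(\log n)$ layers, each performing $O(1)$ amortized operations per update, at $O(\log^2 n)$ amortized time per operation.

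**Credit.** The rebuilding schedule is the logarithmic method of Bentley and Saxe [2]. Replacing a subgraph by its MSF is sparsification [5]. Hierarchies with geometrically spaced rebuilds are common in dynamic graph algorithms [8, 10, 12]. Section 4 reworks and extends the deletions-only algorithm of [10], from which it takes the use of one forest per size scale and the search from the smaller side of a cut. The reconstruction-tree viewpoint was suggested by [3], and logarithms of subtree sizes play a similar role in the analysis of mergeable trees [7]. The new ingredients are the intermediate problem of Section 2.2, the reduction to it with only one logarithmic loss, and its solution in $O(\log^2 n)$ time.

## 2. Preliminaries

### 2.1 Notation and tools

The vertex set $V$ is fixed, $n=|V|\ge2$, and $\ell=\lceil\log_2 n\rceil$. We identify a graph with its edge set, and a component with its vertex set. An edge that is deleted and inserted again counts as a new edge.

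We break ties between weights by insertion time and write $e<f$ if $e$ is lighter than $f$. The MSF is then unique. The symbol $\bot$ means "no edge", and adding or removing $\bot$ does nothing.

An edge *touches* a vertex set $X$ if it has at least one endpoint in $X$. It *leaves* $X$ if it has exactly one. An edge $f$ is *redundant for* $E$ if its endpoints are joined by a path of edges of $E$ that are all lighter than $f$.

We use five standard facts.

- **(F1)** An edge of $E$ lies outside $\mathrm{MSF}(E)$ if and only if it is redundant for $E$, and if and only if it is redundant for $\mathrm{MSF}(E)$.
- **(F2)** The lightest edge of $E$ leaving a vertex set belongs to $\mathrm{MSF}(E)$.
- **(F3)** $\mathrm{MSF}(E\cup E')=\mathrm{MSF}(\mathrm{MSF}(E)\cup E')$.
- **(F4)** $\mathrm{MSF}(E-e)=\mathrm{MSF}(E)-e+e^*$, where the *replacement* $e^*$ is either $\bot$ or one edge outside $\mathrm{MSF}(E)$. In the latter case, $e$ lies on the path of $\mathrm{MSF}(E)$ between the endpoints of $e^*$.
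- **(F5)** For $e\notin E$, we have $\mathrm{MSF}(E+e)=\mathrm{MSF}(E)+e-d$. Here $d$ is the heaviest edge on the cycle in $\mathrm{MSF}(E)+e$, or $\bot$ if there is no cycle.

We also use two standard structures for a forest under links and cuts. Both are deterministic, use linear space, and take $O(\log n)$ time per operation.

- *Dynamic trees* [15, 1] test whether two vertices are connected and return the heaviest edge on the path between them.
- *Euler-tour trees* [8, 10] store a changeable key at each vertex. They test whether two vertices are connected, and they return the number of vertices and the minimum key in the tree of a given vertex.

All other sets are stored in balanced search trees.

### 2.2 The monotone problem

A *monotone structure* maintains an initially empty simple graph $H$ and its MSF. Each edge of $H$ is either *passive* or *active*. There are three operations.

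- **Link$(e)$** inserts $e$ as a passive edge. It is allowed only if there are no active edges and $e$ joins two components of $H$.
- **Add$(f)$** inserts $f$ as an active edge. It is allowed only if $f$ is redundant for $H$.
- **Delete$(e)$** removes any edge $e\in H$ and returns its replacement, or $\bot$.

Link serves to set up a starting forest. The other two operations never decrease a bottleneck distance, which explains the name. An active edge remains active if it later enters the MSF.

**Theorem 3.** *There is a deterministic comparison-based monotone structure that performs any $k$ operations in $O(k\log^2 n)$ time and uses $O(|H|+n\log n)$ space.*

Section 3 derives Theorem 1 from Theorem 3. Section 4 proves Theorem 3, and Section 5 proves Theorem 2.

## 3. The reduction

### 3.1 Chains of graphs

Let $h=2\ell$, so that the graph always has at most $2^h$ edges. A *chain* is a sequence of edge sets
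$$G_0\supseteq G_1\supseteq\dots\supseteq G_h\supseteq G_{h+1}=\emptyset .$$
Given a chain, let $T_j=\mathrm{MSF}(G_j)$. For $0\le j\le h$, define
$$H_j=T_{j+1}\cup(G_j\setminus G_{j+1}),\qquad N_j=H_j\setminus T_j .$$

**Lemma 4.** *For every chain and every $0\le j\le h$, the following hold.*

(a) *$\mathrm{MSF}(H_j)=T_j$.*

(b) *$G_j\setminus T_j$ is the disjoint union of $N_j$ and $G_{j+1}\setminus T_{j+1}$.*

(c) *$|N_j|\le|G_j\setminus G_{j+1}|$.*

(d) *Suppose an edge $e$ is deleted from all sets of the chain, and let $e_i$ be its replacement in $G_i$, possibly $\bot$. Then $H_j$ becomes $H_j+e_{j+1}-e$. If $e_{j+1}\ne\bot$, then before the deletion we have $e\in H_j$ and $e_{j+1}\notin H_j$, and $e_{j+1}$ is redundant for $H_j$.*

*Proof.* Part (a) is (F3).

For (b), note that $G_j$ is the disjoint union of $H_j$ and $G_{j+1}\setminus T_{j+1}$, and that $T_j\subseteq H_j$ by (a).

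For (c), the inclusion $G_{j+1}\subseteq G_j$ gives $|T_{j+1}|\le|T_j|$. Hence
$$|N_j|=|T_{j+1}|+|G_j\setminus G_{j+1}|-|T_j|\le|G_j\setminus G_{j+1}|.$$

For (d), the forest $T_{j+1}$ becomes $T_{j+1}-e+e_{j+1}$, and the set $G_j\setminus G_{j+1}$ changes only by losing $e$ if it contained $e$. Suppose $e_{j+1}\neq\bot$. Then $e\in T_{j+1}\subseteq H_j$. Also $e_{j+1}\in G_{j+1}\setminus T_{j+1}$, so $e_{j+1}\notin H_j$. By (F1), $e_{j+1}$ is redundant for $T_{j+1}$, and therefore for $H_j$. ∎

### 3.2 The algorithm

Let $G$ be the current graph. We keep $T=\mathrm{MSF}(G)$ in a dynamic tree. After update $s$, for $0\le j\le h$, let
$$\tau_j=2^j\lfloor s/2^j\rfloor,\qquad G_j=\{e\in G: e\text{ was inserted at a time}\le\tau_j\}.$$
These sets form a chain with $G_0=G$. They are not stored. We store monotone structures $M_0,\dots,M_h$, called *layers*, with the following invariant.

> **Invariant.** After every update, the graph stored in $M_j$ is $H_j$.

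To *reset* $M_j$, we Delete all its active edges, then Delete its passive edges that are not in $T$, and finally Link the edges of $T$ that it lacks. These operations are all allowed. Afterwards $M_j$ stores exactly $T$, and all its edges are passive.

Update number $s$ has two phases.

**Phase 1: update the forest.**

- If the update inserts $e$, update $T$ by (F5). Let $d$ be the edge discarded there, which may be $e$ or $\bot$.
- If the update deletes $e$, set $d=\bot$ and $e_{h+1}=\bot$. For $j=h,h-1,\dots,0$:
  1. If $e_{j+1}\ne\bot$, call $M_j.\mathrm{Add}(e_{j+1})$.
  2. If $M_j$ contains $e$, set $e_j=M_j.\mathrm{Delete}(e)$. Otherwise set $e_j=\bot$.

  Then replace $T$ by $T-e+e_0$.

**Phase 2: advance the thresholds.** Let $q$ be the largest $j\le h$ such that $2^j$ divides $s$.

1. Let $N$ consist of $d$ and, for each $j\le q$, the edges stored in $M_j$ that are outside the MSF of $M_j$.
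2. Reset $M_0,\dots,M_q$.
3. Add every edge of $N$ to $M_q$.

**Lemma 5.** *Every operation called by the algorithm is allowed, $T$ is updated correctly, and the invariant is maintained.*

*Proof.* Initially all sets are empty. Consider update $s$. During Phase 1, keep the thresholds $\tau_j$ at their values for time $s-1$.

An insertion does not change this chain, because the new edge is later than every threshold. The forest $T$ is correct by (F5).

For a deletion, we use downward induction on $j$. Suppose the computed $e_{j+1}$ is the replacement in $G_{j+1}$. By Lemma 4(d), the Add is allowed, and the two steps turn the old $H_j$ into the new $H_j$. The Add does not change the MSF. So by Lemma 4(a), applied before and after the deletion, $e_j$ is the replacement in $G_j$. For $j=0$, this shows that $T$ is correct.

Thus, after Phase 1, the layers represent the chain with the old thresholds. Its first set $G_0$ is $G$ after a deletion and $G-e$ after an insertion. In both cases, $G\setminus T$ is obtained from $G_0\setminus T_0$ by adding $d$, which is not already in that set. Applying Lemma 4(b) for $j=0,\dots,q$ gives the disjoint union
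$$G\setminus T=N\ \sqcup\ (G_{q+1}\setminus T_{q+1}).\tag{1}$$

Now advance the thresholds to time $s$. The sets $G_0,\dots,G_q$ become $G$, and the other sets do not change.

- For $j>q$, the graph $H_j$ is unchanged.
- For $j<q$, we have $G_j=G_{j+1}=G$, so the new $H_j$ is $T$.
- For $j=q$, the new $T_q$ is $T$. Comparing (1) with Lemma 4(b) for the new chain shows that the new $N_q$ is $N$. So the new $H_q$ is $T\cup N$.

These are the graphs that Phase 2 produces. Its Adds are allowed, because every edge of $N\subseteq G\setminus T$ is redundant for $T$ by (F1). ∎

### 3.3 Cost

Write $G(s)$ and $T(s)$ for the graph and its MSF after update $s$.

**Lemma 6.** *During the first $t$ updates, each layer performs at most $6t$ operations.*

*Proof.* Fix $j$. Layer $j$ is reset exactly at the positive multiples of $2^j$.

*Adds.* Phase 1 makes at most one Add per update. Phase 2 makes Adds to $M_j$ only when $q=j$. By Lemma 4(c), it then makes at most $|G_j\setminus G_{j+1}|$ of them. For $j<h$ this is at most $\tau_j-\tau_{j+1}\le2^j$, and for $j=h$ it is at most $|G|\le2^h$. In total there are at most $t+2^j\lfloor t/2^j\rfloor\le 2t$ Adds.

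*Links.* Just before the reset at time $s$, the passive edges of $M_j$ are the edges of $T(s-2^j)$ that are still in $G$. So the reset Links exactly the edges of $T(s)\setminus T(s-2^j)$. Each update brings at most one edge into $T$, so there are at most $t$ Links in total.

*Deletes.* Each Delete removes an edge inserted by an earlier Add or Link. So there are at most $3t$ Deletes. ∎

*Proof of Theorem 1.* Correctness is Lemma 5. By Lemma 6 and Theorem 3, the $h+1=O(\log n)$ layers take $O(t\log^3 n)$ time in total.

It remains to account for bookkeeping. For each layer we keep its set of active edges, its set of passive edges, and the symmetric difference between the passive set and $T$. Phase 1 changes $O(1)$ elements of these sets per layer, at a total cost of $O(\log^2 n)$ per update.

With these sets, a reset finds each edge it must Delete or Link in $O(\log n)$ time, without scanning $T$. Passive edges always lie in the MSF of their layer (see Section 4). So $N$ is found by scanning the active edges of $M_0,\dots,M_q$, all of which are about to be Deleted. Bookkeeping therefore costs $O(\log^2 n)$ per update plus $O(\log n)$ per layer operation.

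The sets $N_j$ are pairwise disjoint by Lemma 4(b), and $|H_j|\le n+|N_j|$. Hence the space is $O(m+n\log^2 n)$.

The structure of Section 4 has $O(\log n)$ records per vertex, so a vertex has $O(\log^2 n)$ records over all layers. We create them when the vertex first receives an edge, and charge this to that insertion. ∎

## 4. The monotone structure

Let $P$ and $A$ be the sets of passive and active edges, so $H=P\cup A$. Let $F=\mathrm{MSF}(H)$.

We always have $P\subseteq F$. Indeed, $H=P$ is a forest after a Link, an Add does not change $F$, and a Delete removes no edge from $F$ other than the deleted one.

### 4.1 Kruskal's algorithm with a size cap

For an active edge $f$, define
$$C(f)=\text{the component of }P\cup\{g\in A:g\le f\}\text{ that contains the endpoints of }f.$$
This is the component of $f$ just after Kruskal's algorithm processes $f$, if the algorithm starts from the forest $P$. The definition immediately gives a nesting property:
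$$\text{if } f,g\in A,\ g\le f,\text{ and } C(g)\cap C(f)\neq\emptyset,\text{ then } C(g)\subseteq C(f).\tag{2}$$

For $0\le r<\ell$, let
$$A_r=\{f\in A:|C(f)|\le2^r\}.$$
The data structure maintains these sets exactly. Note that $A_0=\emptyset$, because there are no loops.

While repairing $A_r$ after a deletion, we pass through intermediate sets of the following kind. Call $S\subseteq A$ *closed* if, for every $f\in S$, all active edges that are lighter than $f$ and touch $C(f)$ belong to $S$. By (2), each $A_r$ is closed.

The *$S$-clusters* are the components of $P\cup S$. For an $S$-cluster $X$, let $\mu_S(X)$ be the lightest edge of $A\setminus S$ touching $X$, or $\infty$ if there is none. This edge may have both endpoints in $X$. Every edge of $H$ that leaves $X$ belongs to $A\setminus S$.

**Lemma 7.** *Let $S$ be closed.*

(a) *If an $S$-cluster $X$ contains an edge of $S$, and $f$ is the heaviest such edge, then $X=C(f)$ and $f<\mu_S(X)$.*

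(b) *The components of the forest $P\cup(S\cap F)$ are the $S$-clusters.*

*Proof.* (a) The set $X$ is connected by passive edges and active edges no heavier than $f$, so $X\subseteq C(f)$. By closedness, every active edge that is no heavier than $f$ and touches $C(f)$ lies in $S$. This gives both $C(f)\subseteq X$ and $f<\mu_S(X)$.

(b) Let $f\in S\setminus F$. By (F1), its endpoints are joined by a path of lighter edges of $F$. This path lies within $C(f)$, so its active edges belong to $S$. Thus the endpoints of $f$ are connected in $P\cup(S\cap F)$. ∎

Let $g\in A\setminus S$, and let $X$ and $Y$ be the $S$-clusters of its endpoints, possibly with $X=Y$. Call $g$ *$r$-ready* if
$$\mu_S(X)=\mu_S(Y)=g\qquad\text{and}\qquad|X\cup Y|\le2^r .$$

**Lemma 8.** *Let $S\subseteq A_r$ be closed.*

(a) *If $g$ is $r$-ready, then $S+g$ is a closed subset of $A_r$.*

(b) *If $S\ne A_r$, then the lightest edge $g$ of $A_r\setminus S$ is $r$-ready. Moreover $C(g)=X\cup Y$, where $X$ and $Y$ are the $S$-clusters of its endpoints.*

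*Proof.* (a) No edge of $P\cup S\cup\{g\}$ leaves $X\cup Y$, and every other edge touching $X\cup Y$ is active and heavier than $g$. Hence $C(g)\subseteq X\cup Y$, and so $g\in A_r$. For the same reason, every active edge that is lighter than $g$ and touches $C(g)$ is in $S$. So $S+g$ is closed.

(b) Every active edge that is lighter than $g$ and touches $C(g)$ lies in $A_r$ by (2). By the choice of $g$, it lies in $S$. So $C(g)$ is connected by edges of $P\cup S\cup\{g\}$, which gives $C(g)\subseteq X\cup Y$.

By Lemma 7(a), all edges of $S$ in $X$ are lighter than $\mu_S(X)\le g$. Hence $X\subseteq C(g)$, and likewise $Y\subseteq C(g)$.

Thus $X\cup Y=C(g)$, which has at most $2^r$ vertices. We have already seen that no edge of $A\setminus S$ lighter than $g$ touches this set. So $\mu_S(X)=\mu_S(Y)=g$. ∎

### 4.2 Representation

Each vertex has a balanced search tree of its incident active edges, ordered by weight. Each edge has a flag recording whether it is in $F$. There are also $\ell$ Euler-tour forests on $V$, called *levels* $0,\dots,\ell-1$.

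A level *represents* a closed set $S$ if:

- its forest is $P\cup(S\cap F)$; and
- the key of each vertex $x$ is the lightest edge of $A\setminus S$ incident to $x$, or $\infty$ if there is none.

Between operations, level $r$ represents $A_r$. The space is $O(|H|+n\log n)$.

Suppose a level represents $S$. By Lemma 7(b), its trees are the $S$-clusters, and $\mu_S(X)$ is the minimum key in $X$. So in $O(\log n)$ time we can find $|X|$ and $\mu_S(X)$ for the cluster $X$ of a given vertex, or test whether an edge is $r$-ready.

By Lemma 7(a), the edges of $S$ at a vertex $x$ are lighter than the other active edges at $x$. Hence an active edge at $x$ is in $S$ exactly when it is lighter than the key of $x$. To *advance* the key of $x$ means to replace it by the next heavier active edge at $x$, or by $\infty$ if there is none. This is the correct new key when the old key edge is deleted or joins $S$.

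### 4.3 Link and Add

When **Link$(e)$** is called, $A$ is empty. Every level has forest $P$ and all keys are $\infty$. We link $e$ in every level and flag it as an edge of $F$.

Now consider **Add$(f)$** with $f=xy$. Since $f$ is redundant, inserting it does not change $F$. It also does not change $C(g)$ for any old active edge $g$. If $g<f$, then $f$ plays no role in the definition of $C(g)$. If $g>f$, then $x$ and $y$ are already connected in the graph defining $C(g)$.

So we only have to decide which sets $A_r$ receive $f$.

**Lemma 9.** *Let $X$ be the $A_r$-cluster of $x$ and let $\mu=\mu_{A_r}(X)$, both taken before the insertion. After the insertion, $|C(f)|\le2^r$ if and only if $|X|\le2^r$ and $f<\mu$.*

*Proof.* Since $f$ is redundant, $C(f)$ is the component of $x$ in $P\cup\{g\in A:g<f\}$.

If $f<\mu$, no edge of that graph leaves $X$, so $C(f)\subseteq X$. This proves the "if" direction.

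Conversely, suppose $|C(f)|\le2^r$. By (2), all active edges that are lighter than $f$ and touch $C(f)$ are in $A_r$. So $C(f)\subseteq X$. There are two cases.

- If $X$ contains no edge of $A_r$ heavier than $f$, then also $X\subseteq C(f)$. So $|X|\le2^r$. All active edges lighter than $f$ that touch $X=C(f)$ are in $A_r$, so $f<\mu$.
- Otherwise, let $g>f$ be the heaviest edge of $A_r$ in $X$. Lemma 7(a) gives $|X|=|C(g)|\le2^r$ and $f<g<\mu$. ∎

Add$(f)$ inserts $f$ into the search trees of $x$ and $y$, and applies the test of Lemma 9 at every level. If the test succeeds, the level needs no change, because $f\notin F$. If it fails, each of the keys of $x$ and $y$ is replaced by $f$ if $f$ is lighter than that key.

Both Link and Add take $O(\log^2 n)$ time.

### 4.4 Delete

Let $e=uv$ be the edge to delete. In the procedure below, $S$ is the set currently described by the keys of level $r$. The sets $X_u$ and $X_v$ are the current trees of $u$ and $v$ at that level. The flags describe the old MSF until step 3.

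**Delete$(e)$:**

1. Set $\rho=\bot$. If $e$ is active, remove it from the search trees of $u$ and $v$.
2. For $r=0,1,\dots,\ell-1$, do the following at level $r$.
   - **Remove.** Cut $e$ if it is in the forest. Advance each of the keys of $u$ and $v$ that equals $e$. If $\rho\ne\bot$ and $\rho\in S$, link $\rho$.
   - **Grow.** While one of $\mu_S(X_u)$ and $\mu_S(X_v)$ is an $r$-ready edge $g$, *absorb* $g$: advance the keys of both its endpoints, and link $g$ if its endpoints are in different trees.
   - **Look.** If one of $\mu_S(X_u)$ and $\mu_S(X_v)$ is an edge that joins two different trees and is not in the old MSF, set $\rho$ to that edge.
3. If $\rho\neq\bot$, flag it as an MSF edge. Return $\rho$.

In the analysis, unprimed symbols refer to the graph before the deletion, and primed symbols refer to $H'=H-e$. Let $e^*$ be the true replacement, so that $F'=F-e+e^*$.

The next lemma shows in particular that the replacement is discovered before the first level at which it has to be linked.

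**Lemma 10.** *At the end of iteration $r$:*

(i) *level $r$ represents $A'_r$ in $H'$;*

(ii) *$\rho\in\{\bot,e^*\}$;*

(iii) *if $e^*\ne\bot$ and $|C(e^*)|\le2^{r+1}$, then $\rho=e^*$.*

*Proof.* We use induction on $r$. At the start of iteration $r$ we have $\rho\in\{\bot,e^*\}$, and
$$e^*\in A_r\ \Longrightarrow\ \rho=e^*.\tag{3}$$
For $r=0$, this holds because $A_0=\emptyset$. For $r>0$, it is (iii) for the previous iteration.

**The Remove step.** Let $S=A_r-e$. For every $f\in A'$ we have $C'(f)\subseteq C(f)$. Hence $S\subseteq A'_r$, and $S$ is closed in $H'$.

After they are advanced, the keys are correct for $S$. The required forest $P'\cup(S\cap F')$ is obtained from the old forest by removing $e$, and adding $e^*$ if $e^*\in A_r$. By (3), the step does exactly this. So the level now represents $S$ in $H'$.

**The Grow step.** By Lemma 8(a), applied in $H'$, the set $S$ remains a closed subset of $A'_r$ after each absorption.

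An absorbed edge that joins two clusters is the lightest edge leaving either of them, so it is in $F'$ by (F2). An absorbed edge inside one cluster closes a cycle with edges of $F'$, so it is not in $F'$. Hence the level continues to represent $S$.

Suppose the loop ends with $S\ne A'_r$, and let $g$ be the lightest edge of $A'_r\setminus S$. By Lemma 8(b), $g$ is $r$-ready, and $C'(g)$ is the union of the clusters $X$ and $Y$ of its endpoints. Since $A_r-e\subseteq S$, we have $g\notin A_r$. Therefore
$$|C'(g)|\le2^r<|C(g)|.$$
So deleting $e$ split the component $C(g)$, and the part $C'(g)$ contains $u$ or $v$. Thus one of $X,Y$ is $X_u$ or $X_v$, and $g$ is one of the two edges tested by the loop. This contradicts the end of the loop, and proves (i).

**The Look step finds only $e^*$.** Suppose $\mu_S(X)$ leaves the cluster $X$. Then it is the lightest edge of $H'$ leaving $X$, so it belongs to $F'$. If it is not in $F$, it is $e^*$. This proves (ii).

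**The Look step finds $e^*$ in time.** Suppose $e^*\neq\bot$ and $|C(e^*)|\le 2^{r+1}$. By (3), we may assume $|C(e^*)|>2^r$. Let $U$ and $W$ be the components of $u$ and $v$ in
$$P'\cup\{g\in A':g<e^*\}.$$

We first show that $U\ne W$. Let $Z$ be the component of $u$ in $F-e$; it does not contain $v$. The only edge of $F'$ leaving $Z$ is $e^*$. So by (F2), $e^*$ is the lightest edge of $H'$ leaving $Z$. No edge of $P'\subseteq F-e$ leaves $Z$. Hence $U\subseteq Z$, and $v\notin U$.

By (F1) and (F4), the path of $F$ between the endpoints of $e^*$ consists of edges lighter than $e^*$ and passes through $e$. So $e^*$ joins $U$ to $W$. In particular, $u$ and $v$ are still connected in $P'\cup\{g\in A':g\le e^*\}$. It follows that
$$C(e^*)=C'(e^*)=U\sqcup W.$$
One of $U$ and $W$ therefore has at most $2^r$ vertices. By symmetry, let it be $U$.

Consider an edge $g\in A'$ touching $U$.

- If $g<e^*$, then $C'(g)\subseteq U$, so $g\in A'_r$.
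- If $g\ge e^*$, then $C'(g)\supseteq C'(e^*)$ by (2), so $g\notin A'_r$.

No passive edge of $H'$ leaves $U$. Hence $U$ is exactly the $A'_r$-cluster of $u$, and $\mu_{A'_r}(U)=e^*$. By (i), the Look step examines $e^*$. This edge leaves $U$ and is not in $F$, so the step sets $\rho=e^*$. This proves (iii). ∎

*Proof of Theorem 3.* Section 4.3 shows that Link and Add are correct. By Lemma 10(i), Delete restores all levels. If a replacement exists, then $|C(e^*)|\le n\le2^\ell$, so Lemma 10(iii) with $r=\ell-1$ shows that it is returned. Otherwise Lemma 10(ii) shows that $\bot$ is returned.

Each operation takes $O(\log n)$ time per level, plus $O(\log n)$ time per absorption. An absorption at level $r$ moves an active edge into $A_r$.

While an active edge $f$ is present, $C(f)$ never grows: Add leaves it unchanged, Delete can only shrink it, and Link is not allowed. So $f$ leaves $A_r$ only when $f$ itself is deleted. Each Add therefore accounts for at most $\ell$ absorptions.

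Thus $k$ operations take $O(k\ell\log n)=O(k\log^2 n)$ time. The space bound was shown in Section 4.2. ∎

This completes the proof of Theorem 1.

## 5. Short-lived edges

*Proof of Theorem 2.* By Theorem 3 and the bookkeeping bound in Section 3.3, it suffices to show that the layers perform $O(t+\sum_e\log\lambda(e))$ operations in total. Layer $h$ performs $O(t)$ operations by Lemma 6.

Fix $j<h$. Call an edge *$j$-visible* if it belongs to $G(s)$ for some positive multiple $s\le t$ of $2^j$. Let $v_j$ be the number of $j$-visible edges. We count the operations on $M_j$.

- An Add in Phase 1 occurs only when the deleted edge lies in $T_{j+1}\subseteq G_j$. That edge was present at time $\tau_j$, so it is $j$-visible. There are at most $v_j$ such Adds.
- By Lemma 4(c), the number of Adds in Phase 2 at time $s$ is at most the number of edges of $G(s)$ inserted during $(s-2^j,s]$. These edges are $j$-visible, and the intervals are disjoint. There are at most $v_j$ such Adds.
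- The reset at time $s$ makes $|T(s)\setminus T(s-2^j)|$ Links. Inserting or deleting one edge brings at most one edge into the MSF, so this number is at most $|G(s)\,\triangle\,G(s-2^j)|$. Each edge in such a symmetric difference is $j$-visible and occurs in at most two of them. There are at most $2v_j$ Links.

There are no more Deletes than Adds and Links together. So $M_j$ performs at most $8v_j$ operations.

It remains to bound $\sum_j v_j$. An edge of $G(s)$ with $\lambda(e)\le2^{j/2}$ was inserted during the last $\lfloor 2^{j/2}\rfloor$ updates up to time $s$. So at most $(t/2^j)\,2^{j/2}$ of the $j$-visible edges have such a lifetime. Summed over $j$, this is $O(t)$.

On the other hand, a given edge satisfies $\lambda(e)>2^{j/2}$ for at most $1+2\log_2\lambda(e)$ values of $j$. Hence $\sum_j v_j=O(t+\sum_e\log\lambda(e))$. ∎

## 6. Concluding remarks

The reduction of Section 3 uses the monotone structure as a black box. Any monotone structure with amortized operation time $U(n)$ gives a fully dynamic structure with amortized update time $O((U(n)+\log n)\log n)$, apart from initialization.

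We do not close the gap to the $\Omega(\log n)$ lower bound. A natural next target is $O(\log^2 n)$. Going substantially below that deterministically would also improve the $O(\log^2 n/\log\log n)$ bound for deterministic dynamic connectivity [16].
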